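\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,a4wide}
\def\Zm{{\mathbb Z}}
\def\Rm{{\mathbb R}}
\def\leq{\leqslant}
\def\geq{\geqslant}
\newcommand{\G}{\tilde{\mathcal G}_0}
\newcommand{\mT}{\mathcal T}
\newcommand{\mO}{\mathcal O}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\stat}[1]{\par\medskip\noindent\textsc{#1 : }}
\newcommand{\qed}{\hfill$\square$\par}
\makeatletter
\renewcommand{\section}{\@startsection{section}{1}{0mm}
{-1.2\baselineskip}{\baselineskip}{\centering\scshape}}
\renewcommand{\subsection}{\@startsection{subsection}{2}{0mm}
{-\baselineskip}{0mm}{\normalfont\normalsize\bfseries}}
\makeatother

\begin{document}

\begin{center}
{\scshape\Large Connecting orbits of generic time dependent\\[1mm]
Lagrangian systems}
\vspace{.6cm}\\
Claude. Autonomous unpublished manuscript
\end{center}

\begin{itshape}
R\'esum\'e : Pour un lagrangien de Tonelli p\'eriodique en temps sur une
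vari\'et\'e compacte quelconque, g\'en\'erique en topologie $C^r$ avec
$2\leq r<5/2$, on construit des orbites qui visitent dans un ordre
arbitraire des orbites minimisantes prescrites, sans aucune condition sur
leurs classes de cohomologie. Pour un syst\`eme m\'ecanique, il suffit
d'ajouter un potentiel $C^r$-g\'en\'erique, $2\leq r<25/12$.
\vspace{.4cm}

Abstract : For a time-periodic Tonelli Lagrangian on any closed manifold,
generic in the $C^r$ topology with $2\leq r<5/2$, we construct orbits which
visit prescribed minimizing orbits in any order, with no condition on their
cohomology classes. For a mechanical system it is enough to add a
$C^r$-generic potential, $2\leq r<25/12$. If the first Betti number is
positive, these systems have orbits whose speed tends to infinity.
\end{itshape}

\vspace{.8cm}

A convex Lagrangian system has one compact set of minimizing orbits for each
cohomology class of its configuration space. A basic problem is to decide
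whether a single orbit can travel between these sets. Mather \cite{M2}
proposed a variational method for this problem. Bernard \cite{B1} proved that
such orbits exist when the classes are C-equivalent, a relation defined by the
topology of the minimizing sets along a path of classes.

This hypothesis is hard to check, as \cite{B1} points out. It concerns every
class on a path, and the exceptional classes may separate the cohomology space
even when they are nowhere dense. In higher dimension, it and its later
variants have mostly been verified near systems with a special structure, such
as integrable or a priori unstable ones.

We show here that the hypothesis can be dropped for generic Lagrangians. This
holds in the class $C^2$, which is the one used in \cite{B1}, and in a range of
H\"older classes above it which does not depend on the dimension. Nothing is
assumed on the manifold, and the system need not be close to any model. The
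conclusion is also stronger: the orbit passes near prescribed points of the
minimizing sets.

\subsection{}\label{setting}
Let $M$ be a closed connected Riemannian manifold of dimension $n$, with first
Betti number $b_1$, and let $S=\Rm/\Zm$. We give $TM$ the Sasaki metric. By a
\emph{Tonelli Lagrangian} we mean a $C^2$ function $L(x,v,t)$ on $TM\times S$,
superlinear in $v$, with $\partial_v^2L$ positive definite, and such that for
some constant $C$
\begin{equation}\label{energy}
|\partial_tL|\leq C(1+|E|),\qquad E=\partial_vL\cdot v-L .
\end{equation}
Since $\dot E=-\partial_tL$ along extremals, (\ref{energy}) makes the
Euler-Lagrange flow complete. It is preserved when a $C^2$ potential $V(x,t)$
is added to $L$. We call $L$ \emph{mechanical} if it is smooth and is a
polynomial of degree two in $v$. The metric, the magnetic term and the
potential may then all depend on time, and (\ref{energy}) is automatic.

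When $r$ is not an integer, $C^r$ denotes the functions which are locally
limits of smooth functions in the H\"older norm. Let $\mT^r$ be the set of
Tonelli Lagrangians of class $C^r$, with the strong (Whitney) $C^r$ topology.
It is an open subset of $C^r(TM\times S)$, hence a Baire space, and its smooth
elements are dense. A property is \emph{generic} if it holds on a countable
intersection of open dense sets.

\subsection{}
We write $f:TM\to TM$ for the time one map, and $\gamma_z$ for the extremal
with velocity $z\in TM$ at time $0$. We choose linearly a smooth closed form in
each class $c\in H^1(M,\Rm)$, and still denote it by $c$. A curve is
\emph{$c$-minimizing} if it minimizes the action of $L-c$, with fixed
endpoints, on every compact interval of its domain. Following \cite{B1}, we set
$$
\G(c)=\{z\in TM:\ \gamma_z\text{ is $c$-minimizing on }\Rm\}.
$$
This set is nonempty, compact and $f$-invariant. It contains the time zero
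sections of the Mather, Aubry and Ma\~n\'e sets. It also contains that of
$\tilde{\mathcal L}(c)$, the union of the limit sets of $c$-minimizing half
orbits.

The main theorem of \cite{B1} says that, if the classes $c_i$, $i\in\Zm$, are
all C-equivalent, then some orbit visits in turn prescribed neighborhoods of
the sets $\tilde{\mathcal L}(c_i)$. If the sequence is eventually constant at
one end, the orbit can be chosen asymptotic to the corresponding set.

\subsection{}\label{main}
Let us say that $L$ has the \emph{connection property} if the following holds.
Let $I$ be an interval of $\Zm$, finite or not. For $i\in I$, choose any class
$c_i\in H^1(M,\Rm)$, any point $z_i\in\G(c_i)$ and any $\epsilon_i>0$. Then
there are $z\in TM$ and increasing integers $t_i$ such that
$$
d\big(f^{t_i}(z),z_i\big)\leq\epsilon_i\qquad(i\in I).
$$
Moreover, if $I$ has a largest (resp.\ smallest) element $i$, then $\gamma_z$
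is $c_i$-minimizing near $+\infty$ (resp.\ $-\infty$), so that the orbit is
asymptotic to $\tilde{\mathcal L}(c_i)$.

This property implies the conclusion of the theorem of \cite{B1} for every
sequence of classes.

\stat{Theorem A}
{\itshape Let $2\leq r<5/2$. For a generic $L\in\mT^r$, the set $\G(c)$ is
totally disconnected for every $c\in H^1(M,\Rm)$, and $L$ has the connection
property.}

\stat{Theorem B}
{\itshape Let $L$ be mechanical and $2\leq r<25/12$. The same conclusions hold
for $L+V$, where $V$ is a generic element of $C^r(M\times S)$.}

\stat{Corollary 1}
{\itshape These generic systems have an orbit whose closure contains $\G(c)$
for all $c$. If $b_1>0$, they have an orbit whose speed tends to infinity as
$t\to\pm\infty$.}

\stat{Corollary 2}
{\itshape For these generic systems, all cohomology classes force each other
in the sense of \cite{B2}. In particular, any two Lagrangian graphs in $T^*M$
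are joined by an orbit. If one considers only classes in a given bounded set,
this holds on an open dense set of Lagrangians (resp.\ potentials).}

\subsection{}
Let us compare these statements with earlier work. The abstract mechanism of
\cite{M2,B1} was extended by Cheng and Yan \cite{CY} and by Bernard \cite{B2}.
It has led to proofs of Arnold diffusion in high regularity for a priori
unstable and nearly integrable systems, see for instance \cite{CY,BKZ,CX}.

Mather conjectured in \cite[\S 13]{M2} that, when $n\geq2$, adding a
$C^\infty$-generic potential produces an orbit which escapes to infinity.
Du \cite{Du} recently obtained escape at a linear rate for twist maps on tori,
with potentials generic in the $C^{1,\alpha}$ topology, $\alpha<1$.
Corollary 1 gives Mather's statement for mechanical systems with $b_1>0$, in
$C^r(M\times S)$ for $2\leq r<25/12$.

Du, Su and Thieullen \cite{DST} proved that the Aubry set of a fixed class is a
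hyperbolic periodic orbit for a $C^2$-generic potential. Our information on
each class is weaker, but it holds for all classes at once, which is what the
construction of connecting orbits needs. Arnaud, Bonatti and Crovisier
\cite{ABC} proved that $C^1$-generic symplectic diffeomorphisms of a compact
manifold are transitive. That setting corresponds to $r=2$ in Theorem A. Their
connecting lemma covers neither $r>2$ nor perturbations by potentials. Finally,
Takens \cite{Ta}, Herman \cite{He} and Wang \cite{Wa} destroyed all invariant
circles or Lagrangian graphs by small perturbations of \emph{integrable} twist
maps.

\subsection{}
Some bound on $r$ is necessary. For $M=S$ and $r>4$, invariant circles persist
near the Lagrangian $v^2/2$ (see \cite{He}), so the connection property fails
on an open set. We do not claim that $5/2$ and $25/12$ are optimal. We have not
been able to extend Theorem B to all Tonelli Lagrangians, and we do not settle
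Mather's conjecture in the $C^\infty$ topology. Our residual sets need not
contain smooth elements; compare \cite[Theorem 1.5]{Du}. The open sets of
Corollary 2 do contain such elements.

\subsection{}
Section \ref{minim} collects known facts. In section \ref{connect} we deduce
the connection property from total disconnectedness, by a discrete variant of
the method of \cite{M2,B1}.

The rest of the paper proves total disconnectedness. In section
\ref{continua} we adapt an argument of Ma\~n\'e \cite{Mn} and Kato \cite{Ka} on
expansive homeomorphisms. Combined with a theorem of Bernard and Contreras
\cite{BC}, it shows that we only have to exclude \emph{tubes}, that is,
continua of minimizing orbits which stay $\delta$-close for all time. In
section \ref{second} we show that a tube provides a variation along which the
second variation of the action is very small. We then build perturbations which
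make it negative, in section \ref{general} for Theorem A and in section
\ref{potentials} for Theorem B. They are almost concave, with thin strongly
concave ridges. This shape is borrowed from Herman's examples \cite{He}.

\section{Minimization}\label{minim}

\subsection{}\label{apriori}
Minimizers with given endpoints exist and are extremals, see \cite{M1}. Given
$L$, say that a Tonelli Lagrangian $L'$ with energy $E'$ is \emph{close to $L$}
if
$$
|L'-L|+|\partial_tL'-\partial_tL|+|E'-E|\leq1 .
$$
For each $R$ there is $R'$ with the following property. If $L'$ is close to $L$
and $|c|\leq R$, then the $c$-minimizing curves of $L'$ on intervals of length
at least one have speed at most $R'$. Indeed, comparison with a geodesic bounds
the action on each unit interval. By superlinearity the speed is bounded at some
time of this interval, and (\ref{energy}) propagates the bound.

Suppose that $L_j\to L$ in $C^2$ on compact sets, with $L_j$ close to $L$, and
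that $c_j\to c$. Then the flows converge locally uniformly, and limits of
minimizers are minimizers. So the sets $\G(c_j)$ of the $L_j$ stay in a compact
set, and all their limit points belong to the set $\G(c)$ of $L$. We refer to
this as \emph{semi-continuity}.

\subsection{}\label{BCthm}
We use the following result, \cite[Corollary 2]{BC}.

\stat{Theorem (Bernard, Contreras)}
{\itshape For each Tonelli Lagrangian $L$ there is a residual set of
$u\in C^\infty(M\times S)$ such that, for every $c$, the Lagrangian $L+u-c$ has
at most $b_1+1$ ergodic minimizing measures.}
\medskip

Every invariant probability measure carried by $c$-minimizing orbits is
minimizing, see \cite{M1,B1}. Distinct minimal sets carry distinct ergodic
measures. Hence, for these Lagrangians $L+u$, each $\G(c)$ contains at most
$b_1+1$ minimal sets of $f$.

\section{Connecting orbits}\label{connect}

In this section $L$ is a Tonelli Lagrangian such that $\G(c)$ is totally
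disconnected for every $c$.

\subsection{}\label{pairs}
Let $A_c(x,y)$ be the least action of $L-c$ among the curves going from $x$ to
$y$ during $[0,1]$. It is continuous in $(c,x,y)$.

If $z\in\G(c)$, then $\gamma_z|_{[0,1]}$ is the only minimizer between its
endpoints, since a second one would give a minimizer with a corner. So
$z\mapsto(\gamma_z(0),\gamma_z(1))$ is a homeomorphism from $\G(c)$ onto a
compact totally disconnected set $X(c)\subset M^2$. Such a set has finite
partitions into compact pieces of arbitrarily small diameter. By uniqueness and
compactness, a $c$-minimizer on $[0,1]$ whose endpoints are close to those of
$\gamma_z$ has initial velocity close to $z$.

\subsection{}\label{confine}
A \emph{sequence of costs} is a sequence $B_k=A_{c_k}+g_k$, indexed by an
interval of $\Zm$, with $g_k\in C(M^2)$. A configuration $(x_k)$ is
\emph{minimizing} if each finite piece of it minimizes $\sum B_k(x_k,x_{k+1})$
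with fixed ends. Such configurations exist by compactness. An
\emph{interpolation} of $(x_k)$ is a curve which joins $x_k$ to $x_{k+1}$ by a
$c_k$-minimizer on each $[k,k+1]$.

\stat{Lemma}
{\itshape For each neighborhood $U$ of $X(c)$ there are $m(U)\geq1$ and
$\lambda(U)>0$ with the following property. If
$\|B_k-A_c\|_\infty\leq\lambda(U)$ for $|k|\leq m(U)$, then every minimizing
configuration satisfies $(x_0,x_1)\in U$.}

\stat{Proof}
Otherwise, a limit of counterexamples is a bi-infinite minimizing configuration
for $A_c$ with $(x_0,x_1)\notin X(c)$. This is impossible, since its
interpolations are $c$-minimizing. \qed

\subsection{}\label{blocks}
A \emph{block from $c$ to $c'$} is a finite sequence of costs, starting with
$A_c$ and ending with $A_{c'}$, such that all interpolations of all its
minimizing configurations are extremals of $L$. A block from $c$ to $c'$
followed by a block from $c'$ to $c''$ is again a block, because an
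interpolation is $c'$-minimizing across the junction.

We use the following criterion. Let $(x_k)$ be minimizing. Suppose that for
each $k$, near the point $(x_k,x_{k+1})$, the function $g_k(x,y)$ depends only
on $y$ and has differential $c_k-c_{k+1}$ (for the last cost, read $g_k=0$).
Then the interpolations are extremals. Indeed, let $p^-$ and $p^+$ be the
momenta before and after time $k+1$. Varying $x_{k+1}$ gives
$$
(p^--c_k)+(c_k-c_{k+1})-(p^+-c_{k+1})=0,
$$
so $p^-=p^+$.

\subsection{}\label{transition}
\textsc{Lemma : }
{\itshape For all $c',c''$ there is a block from $c'$ to $c''$ whose classes
lie in the segment $[c',c'']$.}

\stat{Proof}
By compactness of the segment, it is enough to treat $c'$ and $c''$ close to a
given class $c$. Choose a neighborhood $U$ of $X(c)$ which is a finite union of
small open sets with disjoint closures. There is a linear map $\eta\mapsto
g_\eta$ from $H^1(M,\Rm)$ to $C(M^2)$ such that, on each of these open sets,
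$g_\eta(x,y)$ is a primitive of $\eta$ evaluated at $y$.

Take $m(U)$ copies of $A_{c'}$, then $A_{c'}+g_{c'-c''}$, then $m(U)$ copies of
$A_{c''}$. If $c'$ and $c''$ are close to $c$, these costs are within
$\lambda(U)$ of $A_c$. They form a block by \ref{confine} and \ref{blocks}.
\qed

\subsection{}\label{visit}
\textsc{Lemma : }
{\itshape Let $z\in\G(c)$ and $\epsilon>0$. There is a block from $c$ to $c$
such that every interpolation of a minimizing configuration has, at some
integer time, a velocity within $\epsilon$ of $z$.}

\stat{Proof}
Put $y_k=\gamma_z(k)$. We give small rewards for following $(y_k)$.

Choose a continuous $\rho_0:M^2\to[0,1]$ which equals $1$ at $(y_0,y_1)$ and is
locally constant on a neighborhood $U_0$ of $X(c)$. By \ref{pairs}, we can take
its support so small that the minimizers with endpoints in it start within
$\epsilon$ of $z$. Set $m_0=m(U_0)$ and $\lambda_0=\lambda(U_0)$.

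Let $\omega(\tau)$ be the largest change of $A_c$ when one argument moves by at
most $\tau$. Fix $\tau$ with $\omega(\tau)<\lambda_0/8$. Choose finitely many
continuous functions $M^2\to[0,1]$, with supports of diameter at most $\tau$
and locally constant on a neighborhood $U_1$ of $X(c)$, such that at each point
of $X(c)$ one of them equals $1$. For $k\neq0$, let $\rho_k$ be one of them
with $\rho_k(y_k,y_{k+1})=1$. Set $m_1=m(U_1)$ and
$\lambda_1=\min(\lambda(U_1),\lambda_0/4)$.

For a large $N$, consider the costs $A_c+g_k$, $|k|\leq N+m_0+m_1$, where
$$
g_0=-\lambda_0\rho_0,\qquad
g_k=-\lambda_1\rho_k\quad(m_1<|k|\leq N),\qquad
g_k=0\quad\text{otherwise}.
$$
Let $(x_k)$ be minimizing. By \ref{confine}, $(x_0,x_1)\in U_0$, and
$(x_k,x_{k+1})\in U_1$ for $m_1<|k|\leq N$. So these costs form a block. It
remains to prove that $\rho_0(x_0,x_1)\neq0$.

Since $(y_k)$ is minimizing for $A_c$, replacing $x_k$ by $y_k$ for $a<k<b$
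increases $\sum A_c$ by at most $4\omega(\tau')$, where
$\tau'=\max(d(x_a,y_a),d(x_b,y_b))$.

Suppose that $g_k(x_k,x_{k+1})=0$ for all $m_1<k\leq N$. The replacement with
$a=m_1+1$ and $b=N+1$ then changes the total cost by at most
$4\omega(\diam M)-\lambda_1(N-m_1-2)$, which is negative for large $N$. Hence
$g_{k_+}(x_{k_+},x_{k_++1})\neq0$ for some $k_+>m_1$. In the same way we find
such an index $k_-<-m_1$.

Now take $a=k_-+1$ and $b=k_+$, so that $a<0$, $b>1$ and $\tau'\leq\tau$. After
the replacement, each $g_k$ with $a<k<b-1$ takes its least value, and each of
$g_a$, $g_{b-1}$ has increased by at most $\lambda_1$. If $\rho_0(x_0,x_1)$
were zero, the total cost would change by at most
$4\omega(\tau)+2\lambda_1-\lambda_0<0$, a contradiction. \qed

\subsection{}\label{connthm}
\textsc{Proposition : }
{\itshape If all the sets $\G(c)$ are totally disconnected, then $L$ has the
connection property and satisfies the conclusions of Corollary 1.}

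\stat{Proof}
Concatenate the blocks given by \ref{visit} for $(z_i,\epsilon_i)$ and the
blocks from $c_i$ to $c_{i+1}$. At a finite end $i$ of $I$, add infinitely many
copies of $A_{c_i}$. Any interpolation of a minimizing configuration is the
orbit required by the connection property.

For the first assertion of Corollary 1, let $\epsilon_i\to0$ and let $z_i$ take
infinitely often each value in a countable dense subset of $\bigcup_c\G(c)$.

For the second, fix a class $\eta\neq0$ and concatenate the blocks from
$i\eta$ to $(i+1)\eta$, $i\in\Zm$, given by \ref{transition}. We get an
extremal which is $c_k$-minimizing on $[k,k+1]$, with $|c_k|\to\infty$ as
$|k|\to\infty$. Curves which run many times along loops spanning
$H_1(M,\Rm)$ show that $\max A_c/|c|\to-\infty$ as $|c|\to\infty$. On the other
hand, if the speed of an extremal is bounded at some time of $[k,k+1]$, it is
bounded on the whole interval, and its action for $L-c_k$ is $O(1+|c_k|)$.
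Hence the speed tends to infinity. \qed

\section{Continua of minimizing orbits}\label{continua}

\subsection{}\label{mane}
A continuum is a nonempty compact connected set. We use two classical facts
\cite{Na}. The continua of a compact metric space form a compact space for the
Hausdorff distance. Moreover, if $x$ belongs to a continuum $K$, there is a
continuous increasing path of continua from $\{x\}$ to $K$.

Ma\~n\'e \cite{Mn} proved that minimal expansive systems are totally
disconnected, and Kato \cite{Ka} extended this to continuum-wise expansive
systems. We need a version at one fixed scale which allows several minimal
sets. The first three steps below follow their scheme.

\stat{Lemma}
{\itshape Let $f$ be a homeomorphism of a compact metric space $X$ with at most
$l$ minimal sets, and let $\theta=1/(4l+4)$. If $X$ contains a continuum of
diameter at least $\delta>0$, then it contains a continuum $\Gamma$ such that}
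\begin{equation}\label{tube}
\diam\Gamma\geq\theta\delta,\qquad
\diam f^j(\Gamma)\leq\delta\quad\text{for all }j\in\Zm .
\end{equation}

\stat{Proof}
Suppose not. By compactness there is $m\geq1$ such that, for every continuum
$\Gamma$,
\begin{equation}\label{expand}
\diam\Gamma\geq\theta\delta\ \Longrightarrow\
\max_{|j|\leq m}\diam f^j(\Gamma)>\delta .
\end{equation}
Call a continuum $\Gamma$ \emph{unstable} if $\diam f^j(\Gamma)\leq\delta$ for
all $j\leq0$.

\emph{Step 1.} For each $N$ there is a continuum $\Gamma_N$ with
$\max_{|j|\leq N}\diam f^j(\Gamma_N)=\delta$. Let the maximum be reached at
$j_N$. Replacing $f$ by $f^{-1}$ if necessary, we can suppose that $j_N\geq0$
for infinitely many $N$. A limit of the corresponding continua
$f^{j_N}(\Gamma_N)$ is unstable and has diameter $\delta$.

\emph{Step 2.} Let $\diam'$ be the diameter for the metric
$d'(x,y)=\max_{-m\leq j\leq0}d(f^jx,f^jy)$. We claim that, if $\Gamma$ is
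unstable and $\diam'\Gamma\geq\theta\delta$, then for every $p\geq m$ the set
$f^p(\Gamma)$ contains an unstable continuum with $\diam'=\delta$.

Put $\Gamma_0=\Gamma$. Let $\Gamma_j=f(\Gamma_{j-1})$ if this set has diameter
at most $\delta$. Otherwise let $\Gamma_j$ be a subcontinuum of it of diameter
$\delta$, and call $j$ a cutting time. All the $\Gamma_j$ are unstable. By
(\ref{expand}), the first cutting time is at most $m$, and each cutting time is
followed by another one within $m$ steps. The last cutting time $j\leq p$ thus
satisfies $j\geq p-m$. Since $\Gamma_p=f^{p-j}(\Gamma_j)$, we get
$\diam'\Gamma_p=\delta$.

\emph{Step 3.} Let $F$ consist of one point of each minimal set, and let
$U=\{x:d'(x,F)<\theta\delta\}$. A continuum $K$ with $\diam'K=\delta$ is not
covered by $l$ balls of $d'$-radius $2\theta\delta$. Indeed, some function
$d'(x,\cdot)$ maps $K$ onto $[0,\delta]$, and $4l\theta<1$. So $K$ contains a
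point at $d'$-distance at least $2\theta\delta$ from $F$, and hence a continuum
with $\diam'=\theta\delta$ which is disjoint from $U$.

Fix $p\geq m$. Alternating this remark with Step 2, we get continua $K_j$
disjoint from $U$ with $K_{j+1}\subset f^p(K_j)$. So some forward orbit of
$f^p$ avoids $U$, and $f^p$ has a minimal set $Y_p\subset X\setminus U$.

\emph{Step 4.} The set $\bigcup_{0\leq j<p}f^j(Y_p)$ is minimal for $f$. It is
therefore the same set $Y$ for infinitely many primes $p$. Fix $y\in Y$. Since
$U$ meets $Y$, the set $\{j\in\Zm:f^j(y)\in U\}$ has bounded gaps. But it
misses a residue class modulo each of these primes. By the Chinese remainder
theorem it has arbitrarily long gaps, a contradiction. \qed

\subsection{}\label{notube}
From now on $\theta=1/(4b_1+8)$, which corresponds to $l=b_1+1$. An
\emph{$(R,\delta)$-tube} of a Lagrangian is a continuum $\Gamma\subset\G(c)$,
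with $|c|\leq R$, which satisfies (\ref{tube}). The following statement is
proved in sections \ref{second} to \ref{potentials}.

\stat{Proposition}
{\itshape Let $L$ be a smooth Tonelli Lagrangian and let $R>0$.

(a) If $2\leq r<5/2$, there are smooth functions $P_\delta$, supported in a
fixed compact subset of $TM\times S$, such that $\|P_\delta\|_{C^r}\to0$ as
$\delta\to0$ and $L+P_\delta$ has no $(R,\delta)$-tube for small $\delta$.

(b) If $L$ is mechanical and $2\leq r<25/12$, there are smooth potentials
$V_\delta$ such that $\|V_\delta\|_{C^r}\to0$ and $L+V_\delta$ has no
$(R,\delta)$-tube for small $\delta$.}

\subsection{}
\textsc{Proof of Theorems A and B : }
Let $\mO(R,\epsilon)$ be the set of Lagrangians (resp.\ potentials) for which
no set $\G(c)$ with $|c|\leq R$ contains a continuum of diameter at least
$\epsilon$. By semi-continuity and compactness of the space of continua,
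$\mO(R,\epsilon)$ is open. For the same reason, the absence of
$(R,\delta)$-tubes is an open condition.

To see that $\mO(R,\epsilon)$ is dense, we make three arbitrarily small
perturbations. The first makes the Lagrangian smooth. The second, given by
\ref{notube}, removes the $(R,\delta)$-tubes for some $\delta\leq\epsilon$. The
third is a potential given by \ref{BCthm}, so small that there is still no such
tube. By Lemma \ref{mane}, the result belongs to $\mO(R,\epsilon)$.

On the residual set $\bigcap_j\mO(j,1/j)$ all the sets $\G(c)$ are totally
disconnected. Proposition \ref{connthm} then gives both theorems and
Corollary 1. \qed

\subsection{}
\textsc{Proof of Corollary 2 : }
Each weak KAM solution $u$ of class $c$ defines a compact invariant set of
calibrated orbits. This set is contained in $\G(c)$ and projects
homeomorphically onto a set $\mathcal I(u)\subset M$. By
\cite[Theorem 0.11]{B2}, $c$ is interior to its forcing class provided that,
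for every such $u$, every cohomology class contains a form whose support is
disjoint from $\mathcal I(u)$.

Let $\epsilon$ be less than the injectivity radius of $M$. Consider a system in
$\mO(R,\epsilon)$ and a class with $|c|\leq R$. The components of
$\mathcal I(u)$ have diameter less than $\epsilon$. So $\mathcal I(u)$ is a
finite disjoint union of compact sets, each contained in an embedded open ball.
Every closed form is then exact near $\mathcal I(u)$, and the condition above
holds. Since the ball $|c|\leq R$ is connected, all its classes force each
other. The assertion on Lagrangian graphs is \cite[Proposition 0.10]{B2}. \qed

\section{The second variation along a tube}\label{second}

We fix a smooth $L$, the numbers $R$ and $r$, and the speed bound $R'$ of
\ref{apriori}. From now on $\delta$ is small. The constants $C$, and those
implied by $O(\cdot)$, do not depend on $\delta$, on the class $c$ or on the
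tube.

\subsection{}\label{chart}
Let $P=P_\delta$ be a smooth potential, or a smooth function supported in a
fixed compact set, with $\|P\|_{C^2}\to0$. Suppose that $\Gamma\subset\G(c)$ is
an $(R,\delta)$-tube of $L+P$. Let $z,z'\in\Gamma$ and $\gamma=\gamma_z$. The
Hamiltonians of the $L+P$ are bounded in $C^2$ on compact sets, so their flows
are uniformly Lipschitz there for times in $[0,1]$. Hence
$$
\gamma_{z'}=\exp_\gamma\xi,\qquad|\xi|+|\dot\xi|\leq C\delta\quad\text{on }\Rm,
$$
where the dot denotes the covariant derivative along $\gamma$.

For a function $G$ on $TM\times S$ and a small vector field $y$ along $\gamma$,
we write $G(t,Y)$, with $Y=(y,\dot y)$, for the value of $G$ on the velocity of
the curve $\exp_\gamma y$. We denote by $D$ the derivative with respect to $Y$.
For $\lambda\geq0$, set
$$
\chi_\lambda(t)=e^{-\lambda\sqrt{1+t^2}} .
$$
Then $|\dot\chi_\lambda|\leq\lambda\chi_\lambda$,
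$\chi_\lambda^k=\chi_{k\lambda}$ and $\int\chi_\lambda\leq2/\lambda$. Put
$X=(\xi,\dot\xi)$ and $\hat\xi=(0,\xi)$. The pair formed by $\chi_\lambda\xi$
and its derivative is
$$
Z_\lambda=\chi_\lambda X+\dot\chi_\lambda\hat\xi .
$$

\subsection{}\label{soft}
A direct Taylor expansion would give the next lemma with $\delta^2$ in place of
$\delta^3$ in the conclusion. We gain one power because, near a minimizer, the
cubic term of the action is controlled by the quadratic and quartic ones. The
principle is that of Glaeser's inequality for nonnegative functions \cite{Gl}.

\stat{Lemma}
{\itshape Suppose that, for $0\leq s\leq3$, $0\leq\lambda\leq\delta$,
$j\in\Zm$, and every $C^1$ field $\zeta$ along $\gamma$ with
$Z=(\zeta,\dot\zeta)$,
\begin{equation}\label{first}
\Big|\int_j^{j+1}DP(t,sZ_\lambda)[Z]\,dt\Big|
\leq C\delta^3\sup_{[j,j+1]}|Z| .
\end{equation}
Then}
\begin{equation}\label{lower}
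\int_\Rm D^2P(t,0)[Z_\delta,Z_\delta]\,dt\geq-C\delta^3 .
\end{equation}

\stat{Proof}
Let $\ell=L-c$ and $\ell_k=D^k\ell(t,0)$. The derivatives of $\ell(t,Y)$ of
order at most four are uniformly bounded near $Y=0$. Set
$$
q(\lambda)=\int_\Rm\ell_2[Z_\lambda,Z_\lambda]\,dt,\qquad
T(\lambda)=\int_\Rm\chi_\lambda\,\ell_3[X,X,X]\,dt .
$$
By truncation, exponentially decaying variations are allowed both in the
Euler-Lagrange equation and in the minimality of $\gamma$. Let
$0<\lambda\leq\delta$, and note that
$\lambda\delta^2\leq\delta^3\leq\delta^4/\lambda$.

Test the Euler-Lagrange equations of $\gamma_{z'}$ and of $\gamma$ against
$\chi_{2\lambda}\xi$, and subtract. The terms containing $P$ are
$O(\delta^4/\lambda)$ by (\ref{first}), since $X=Z_0$. Taylor's formula gives
$$
\int\ell_2[X,Z_{2\lambda}]+\frac12\int\ell_3[X,X,Z_{2\lambda}]
=O(\delta^4/\lambda).
$$
We have the identity
$$
\ell_2[X,Z_{2\lambda}]
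=\ell_2[Z_\lambda,Z_\lambda]-\dot\chi_\lambda^2\,\ell_2[\hat\xi,\hat\xi].
$$
So the first integral is $q(\lambda)+O(\lambda\delta^2)$. The second is
$T(2\lambda)+O(\delta^3)$. Therefore
\begin{equation}\label{qT}
T(2\lambda)=-2q(\lambda)+O(\delta^4/\lambda).
\end{equation}

Next, compare $\gamma$ with $\exp_\gamma(3\chi_\lambda\xi)$. By minimality,
$$
\int\big((\ell+P)(t,3Z_\lambda)-(\ell+P)(t,0)\big)\,dt\geq0 .
$$
The contribution of $P$ is $O(\delta^4/\lambda)$, by integration of
(\ref{first}) in $s$. So is the linear term of $\ell$, because
$\int\ell_1[Z_\lambda]=-\int DP(t,0)[Z_\lambda]$. So is the Taylor remainder of
order four. Since
$\int\ell_3[Z_\lambda,Z_\lambda,Z_\lambda]=T(3\lambda)+O(\delta^3)$, we are
left with
$$
\tfrac92\,q(\lambda)+\tfrac92\,T(3\lambda)\geq-C\delta^4/\lambda .
$$
If $3\lambda/2\leq\delta$, we can use (\ref{qT}) at $3\lambda/2$ and get
$$
q(3\lambda/2)\leq\tfrac12\,q(\lambda)+C\delta^4/\lambda .
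$$
The number $q^*=\sup_{0<\lambda\leq\delta}\lambda q(\lambda)$ is finite,
because $|q(\lambda)|\leq C\delta^2/\lambda$. The last inequality gives
$q^*\leq\frac34q^*+C\delta^4$. Hence $q(\delta)\leq C\delta^3$.

Finally, the second variation of $\ell+P$ at the minimizer $\gamma$ is
nonnegative. In the direction $\chi_\delta\xi$, this says that the integral in
(\ref{lower}) is at least $-q(\delta)$. \qed

\section{General perturbations}\label{general}

\subsection{}\label{profile}
Fix $0<\nu<1/20$, to be taken small in terms of $r$, and set
$$
h=\delta^{1+\nu},\qquad w=\delta^{2+2\nu}.
$$
The ridges will have spacing $h$ and width $w$. In the rest of the paper, sums
over $k$ run over the nonzero elements of $(2\pi/h)\Zm$. Comparison with an
integral gives, for each fixed exponent $\beta$,
\begin{equation}\label{sums}
\sum_k|k|^{\beta}(1+w|k|)^2e^{-w|k|}\leq
\begin{cases}
Chw^{-1-\beta}&\text{if }\beta>-1,\\
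Ch|\log\delta|&\text{if }\beta\leq-1 .
\end{cases}
\end{equation}
Define the $h$-periodic function
$$
\Psi(y)=\delta^2\sum_kk^{-2}e^{-w|k|}e^{iky}.
$$
Since $\delta^2h/w=\delta^{1-\nu}$, we get from (\ref{sums})
\begin{equation}\label{Psisize}
\|\Psi\|_{C^1}\leq\delta^3,\qquad
\|\Psi''\|_\infty\leq C\delta^{1-\nu},\qquad
\|\Psi'''\|_\infty\leq C\delta^{1-\nu}/w .
\end{equation}
Poisson's summation formula gives
$$
\Psi''(y)=\delta^2\Big(1-\frac h\pi\sum_{j\in\Zm}\frac w{w^2+(y-jh)^2}\Big).
$$
Consequently
\begin{equation}\label{ridge}
\Psi''\leq\delta^2\ \text{ everywhere},\qquad
\Psi''(y)\leq-\delta^{1-\nu}/10\ \text{ if }d(y,h\Zm)\leq w .
\end{equation}

\subsection{}
\textsc{Proof of Proposition \ref{notube} (a) : }
Choose a smooth embedding $(m_1,\dots,m_N)$ of $TM$ in a Euclidean space.
Extend each $m_l$ from $TM\times\{0\}$ to $TM\times[0,1]$ so that it is
constant along the orbits of $L$. Let $\rho\geq0$ be smooth, compactly
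supported in $TM\times(0,1)$, and equal to $1$ on
$\{|v|\leq R'\}\times[1/3,2/3]$. Set
$$
P=\rho\sum_l\Psi\circ m_l,
$$
extended periodically in time. By (\ref{Psisize}) and interpolation,
$$
\|P\|_{C^1}\leq C\delta^3,\qquad
\|P\|_{C^r}\leq C\delta^{1-\nu}w^{2-r}=C\delta^{1-\nu-(2+2\nu)(r-2)} .
$$
The first bound implies (\ref{first}). The second tends to zero if $\nu$ is
small, because $r<5/2$.

In the variables $(x,\partial_v(L+P))$, an orbit of $L+P$ of bounded speed
solves Hamilton's equations for $L$ with an error $O(\|P\|_{C^1})$. By
Gronwall's lemma, each $m_l$ varies by $O(\delta^3)$ along such an orbit during
$[0,1]$. This is much less than $w$.

Suppose that $\Gamma$ is an $(R,\delta)$-tube of $L+P$. For some index $l_0$,
the interval $m_{l_0}(\Gamma)$ has length at least $\delta/C$, which exceeds
$h$. Choose $z\in\Gamma$ with $m_{l_0}(z)\in h\Zm$, and then $z'\in\Gamma$ with
$|m_{l_0}(z')-m_{l_0}(z)|\geq\delta/(2C)$. With the notation of \ref{chart},
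$$
D^2P(t,0)[Z_\delta,Z_\delta]
=\rho\sum_l\Psi''(m_l)\,\big(Dm_l[Z_\delta]\big)^2+O(\delta^3|Z_\delta|^2).
$$
By (\ref{ridge}), each term on the right is at most $C\delta^4\chi_\delta^2$,
and the integral of this bound over $\Rm$ is $O(\delta^3)$.

Consider now the term $l=l_0$ for $t\in[1/3,2/3]$. There $\rho=1$, and
$m_{l_0}$ is within $w$ of $h\Zm$. Since $Z_\delta=X+O(\delta^2)$ on $[0,1]$,
$$
Dm_{l_0}[Z_\delta]=m_{l_0}(t,X)-m_{l_0}(t,0)+O(\delta^2)
=m_{l_0}(z')-m_{l_0}(z)+O(\delta^2).
$$
This term is therefore at most $-\delta^{3-\nu}/C$ on $[1/3,2/3]$. Altogether
$$
\int_\Rm D^2P(t,0)[Z_\delta,Z_\delta]\,dt\leq C\delta^3-\delta^{3-\nu}/C,
$$
which contradicts (\ref{lower}) for small $\delta$. \qed

\section{The case of potentials}\label{potentials}

We now prove Proposition \ref{notube} (b). A potential does not depend on the
velocity, so its ridges cannot follow all the orbits. Instead we place them on
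slightly curved hypersurfaces of $M\times S$, which act mainly on the orbits
tangent to them. Integration along such an orbit integrates the profile to the
order one half, so we start from a derivative of order one half of $\Psi$.

\subsection{}\label{walls}
Fix finitely many charts, each with a compact subset $K$, such that the
interiors of the sets $K$ cover $M$. Estimates in coordinates are made on fixed
compact neighborhoods of these sets. Let $B$ bound the speed, in coordinates,
of the curves of speed at most $R'+1$. Since $L$ is mechanical, its equation is
$$
\ddot x=F(x,\dot x,t),
$$
where $F$ is a polynomial of degree at most two in $\dot x$. Adding a potential
$V$ adds to $F$ the gradient of $V$ for the kinetic metric.

When $\|V\|_{C^2}\leq1$, these equations are uniformly Lipschitz at bounded
speed. Fix $t_1=1/2$ and $t_2\in(1/2,1)$ close to $t_1$. By Taylor's formula at
$t_1$, two nearby extremals of $L+V$ of speed at most $R'$ satisfy
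\begin{equation}\label{twotimes}
d(z,z')\leq C\max_{j=1,2}d\big(\gamma_z(t_j),\gamma_{z'}(t_j)\big).
\end{equation}

Set $\sigma=\delta^{1/3}$ and $\kappa=C_0\sigma$, with $C_0\geq2$ chosen below.
An index $\alpha$ consists of a chart, a point $x^0\in\sigma\Zm^n\cap K$, a
time $t_0\in\{t_1,t_2\}$, a coordinate $l\in\{1,\dots,n\}$, and a slope
$p\in\sigma^2\Zm$ with $|p|\leq B+1$. There is a quadratic form $Q_\alpha$ on
$\Rm^{n+1}$, with bounded coefficients and independent of $p$, such that
$$
Q_\alpha(v,1)=2\kappa-F_l(x^0,v,t_0)\quad\text{for all }v\in\Rm^n .
$$
This is the essential use of the hypothesis that $L$ is mechanical. Put
\begin{align*}
\phi_\alpha(x,t)&=x_l-x^0_l-p(t-t_0)+\tfrac12Q_\alpha(x-x^0,t-t_0),\\
\rho_\alpha(x,t)&=\rho\big((x-x^0)/\sigma,(t-t_0)/\sigma\big).
\end{align*}
Here $\rho\geq0$ is a fixed smooth function, compactly supported in
$\{|t|<2\}$, and equal to $1$ on $\{|x|\leq n+B+1,\ |t|\leq1\}$.

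Call a $C^2$ curve $x:[0,1]\to M$ \emph{almost extremal} if its speed is at
most $R'+1$ and $|\ddot x-F(x,\dot x,t)|\leq\sigma$ in the charts. Given such a
curve, we only consider the indices $\alpha$ for which its graph meets the
support of $\rho_\alpha$. For $|t-t_0|\leq4\sigma$ we then have
$x(t)=x^0+O(\sigma)$, and the function $u_\alpha(t)=\phi_\alpha(x(t),t)$
satisfies
$$
\ddot u_\alpha=\ddot x_l+Q_\alpha(\dot x,1)+O(\sigma)=2\kappa+O(\sigma).
$$
The implied constant does not depend on $C_0$ as long as $\kappa\leq1$. We fix
$C_0$ so large that $\kappa\leq\ddot u_\alpha\leq3\kappa$.

Write $t=t_0+\sigma\tau$ and $u_\alpha(t)=\delta\Phi_\alpha(\tau)$. Since
$\delta=\sigma^3$,
\begin{equation}\label{convex}
C_0\leq\Phi_\alpha''\leq3C_0\quad\text{on }[-4,4].
\end{equation}
Let $J_\alpha=|\Phi_\alpha'(0)|=|\dot u_\alpha(t_0)|/\sigma^2$, so that
$J_\alpha\leq C\sigma^{-2}$. For a given curve, the data other than $p$ take
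boundedly many values. Moreover, replacing $p$ by $p+\sigma^2$ changes
$\Phi_\alpha'(0)$ by $-1$. Hence
\begin{equation}\label{count}
\#\{\alpha:\ j\leq J_\alpha<j+1\}\leq C\quad\text{for every }j\geq0 .
\end{equation}

\subsection{}\label{size}
Define the real $h$-periodic function $\psi(y)=\sum_k\psi_ke^{iky}$ by
$$
\psi_k=\delta^2k^{-2}e^{-w|k|}\sqrt{\frac{\sigma|k|}{2\pi}}\;
e^{-i\pi\sgn(k)/4}.
$$
Given real shifts $\omega_\alpha$, set
$$
V=\sum_\alpha\rho_\alpha\,\psi(\phi_\alpha+\omega_\alpha),
$$
extended periodically in time. All frequencies satisfy $|k|\delta\geq1$, and
in particular $|k|\geq1/\sigma$.

\stat{Lemma}
{\itshape The shifts can be chosen so that
$\|V\|_{C^j}\leq\delta^{1/6-3\nu}w^{2-j}$ for $j=1,2,3$.}

\stat{Proof}
Take the $\omega_\alpha$ independent and uniformly distributed in $[0,h]$. Fix
a point, and a partial derivative $\partial$ of order $j$. The contribution of
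$\alpha$ to $\partial V$ is
$$
\sum_k\psi_ke^{ik\omega_\alpha}\,\partial(\rho_\alpha e^{ik\phi_\alpha}),
\qquad\text{with }|\partial(\rho_\alpha e^{ik\phi_\alpha})|\leq C|k|^j .
$$
It has mean zero. By (\ref{sums}) it is bounded by $CB_j$, where
$$
B_j=\delta^2\sigma^{1/2}hw^{1/2-j}=\delta^{1/6-2\nu}w^{2-j}.
$$
By Parseval's identity and (\ref{sums}), its variance is at most
$CB_j^2(w/h)|\log\delta|$.

At most $C\sigma^{-2}=C\delta^{-2/3}$ indices contribute at the point, and
$w/h=\delta^{1+\nu}$. So the total variance is at most $B_j^2$. By Bernstein's
inequality, $|\partial V|>B_j\log^2\delta$ has probability at most
$2\exp(-\log^2\delta/C)$, which is smaller than any power of $\delta$.

For all shifts we have $\|V\|_{C^4}\leq\delta^{-C}$. So it suffices to control
the derivatives on a net of polynomially many points in $1/\delta$. For some
shifts we thus have $|\partial V|\leq CB_j\log^2\delta$ everywhere, for
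$j=1,2,3$. Since $V$ vanishes at $t=0$, the lemma follows. \qed
\medskip

We fix these shifts. Then $\|V\|_{C^1}\leq w$ and $\|V\|_{C^2}\leq1$. By
interpolation,
$$
\|V\|_{C^r}\leq C\delta^{1/6-3\nu-(2+2\nu)(r-2)} .
$$
This tends to zero if $\nu$ is small, because $r<25/12$.

\subsection{}\label{firstvar}
We estimate the first variation. Consider an almost extremal curve, and an
amplitude $a(\tau)$ supported in $[-2,2]$. Van der Corput's lemma
\cite[Chapter VIII]{St} and (\ref{convex}) give
$$
\Big|\int a\,e^{ik\delta\Phi_\alpha}d\tau\Big|
\leq\frac{C\|a\|_{C^1}}{|k\delta|^{1/2}(1+J_\alpha)} .
$$
Here we use the second derivative test if $J_\alpha\leq12C_0$, and the first
derivative test otherwise. Since $\sigma^{3/2}=\delta^{1/2}$, we have
$\sigma|k\psi_k|\,|k\delta|^{-1/2}\leq\delta^2|k|^{-1}e^{-w|k|}$. So, for
amplitudes $a_{\alpha,k}$ of $C^1$ norm at most one in the variable $\tau$,
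(\ref{sums}) and (\ref{count}) give
\begin{equation}\label{vdc}
\sum_{\alpha,k}|k\psi_k|\,\Big|\int a_{\alpha,k}\,e^{iku_\alpha}dt\Big|
\leq C\delta^2h\log^2\delta\leq\delta^3 .
\end{equation}
Let $\eta$ be a vector field along the curve. Applying (\ref{vdc}) to the
amplitudes $i\rho_\alpha\,d\phi_\alpha(\eta)+k^{-1}d\rho_\alpha(\eta)$, where
$d$ is the differential in $x$, we obtain
\begin{equation}\label{dV}
\Big|\int_0^1dV(\eta)\,dt\Big|\leq C\delta^3\|\eta\|_{C^1}.
\end{equation}

\subsection{}\label{secondvar}
For the second variation we need the leading term. Let $\gamma$ be an extremal
of $L+V$ on $[0,1]$ of speed at most $R'$, and let $\zeta$ be a $C^2$ field
along $\gamma$. Put $a_\alpha=\rho_\alpha\,(d\phi_\alpha(\zeta))^2\geq0$. Call
$\alpha$ \emph{tangent} if $\Phi_\alpha$ has a critical point
$\tau_\alpha\in[-3,3]$, and then let $u_\alpha^*=\delta\Phi_\alpha(\tau_\alpha)$.
By (\ref{convex}) and (\ref{count}), there are at most $C$ tangent indices. We
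write $\nabla^2$ for the Riemannian Hessian in $x$.

\stat{Lemma}
{\itshape There are numbers $\mu_\alpha\in[1/C,C]$ such that}
$$
\int_0^1\nabla^2V(\zeta,\zeta)\,dt
=\sum_{\alpha\text{ tangent}}\mu_\alpha\,a_\alpha(\tau_\alpha)\,
\Psi''(u_\alpha^*+\omega_\alpha)+O\big(\delta^2\|\zeta\|_{C^2}^2\big).
$$

\stat{Proof}
We may suppose $\|\zeta\|_{C^2}=1$. Along $\gamma$,
$$
\nabla^2(\rho_\alpha e^{ik\phi_\alpha})(\zeta,\zeta)
=(-k^2a_\alpha+ka_{\alpha,k})\,e^{iku_\alpha},
$$
where $\|a_\alpha\|_{C^2}\leq C$ and $\|a_{\alpha,k}\|_{C^1}\leq C/\sigma$ in
the variable $\tau$. By (\ref{vdc}), the terms $a_{\alpha,k}$ contribute
$O(\delta^3/\sigma)$. It remains to evaluate
\begin{equation}\label{mainsum}
-\sum_{\alpha,k}k^2\psi_ke^{ik\omega_\alpha}\,\sigma I_{\alpha,k},
\qquad I_{\alpha,k}=\int a_\alpha e^{ik\delta\Phi_\alpha}d\tau .
\end{equation}

The higher derivatives of $\gamma$ are not uniformly bounded, so we first
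replace the phase by a smooth one. Set $\tau_\alpha=0$ if $\alpha$ is not
tangent. Consider the extremal of $L$ which has the same position and velocity
as $\gamma$ at $\tau=\tau_\alpha$, and let $\bar\Phi$ be its phase. Since
$\|V\|_{C^1}\leq w$, the two curves are $Cw$-close in $C^2$. Thus
$$
\|\Phi_\alpha-\bar\Phi\|_{C^2[-4,4]}\leq Cw/\delta,
$$
and the two phases agree to first order at $\tau_\alpha$. In particular
$1\leq\bar\Phi''\leq C$. For $j\geq3$, the derivative of order $j$ of
$\bar\Phi$ is $O(\sigma^{j-3})$, hence bounded. Now
$$
I_{\alpha,k}=\int\bar a\,e^{ik\delta\bar\Phi}d\tau,\qquad
\bar a=a_\alpha e^{ik\delta(\Phi_\alpha-\bar\Phi)},\qquad
\|\bar a\|_{C^2}\leq C(1+w|k|)^2 .
$$

If $\alpha$ is not tangent, then $|\bar\Phi'|\geq(1+J_\alpha)/C$ on $[-2,2]$.
Two integrations by parts show that $I_{\alpha,k}=O(E_{\alpha,k})$, where
$$
E_{\alpha,k}=(1+w|k|)^2\,|k\delta|^{-3/2}(1+J_\alpha)^{-2}.
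$$
If $\alpha$ is tangent, then $J_\alpha\leq C$. Put
$\mu_\alpha=\bar\Phi''(\tau_\alpha)^{-1/2}$. The method of stationary phase
gives
$$
I_{\alpha,k}=\mu_\alpha a_\alpha(\tau_\alpha)\sqrt{\frac{2\pi}{|k|\delta}}\;
e^{iku_\alpha^*+i\pi\sgn(k)/4}+O(E_{\alpha,k}).
$$
Let us recall why two derivatives of the amplitude suffice for this error term.
Take a variable $y$ in which $\bar\Phi=\bar\Phi(\tau_\alpha)+y^2$. Subtract
from the amplitude its affine Taylor polynomial times a fixed cutoff; the
classical expansion \cite{St} applies to that part. The derivative of order
$j\leq2$ of the remainder is $O(\|\bar a\|_{C^2}|y|^{2-j})$. Split the
remainder smoothly at $|y|=|k\delta|^{-1/2}$. Bound the inner part directly,
and integrate the outer part by parts twice. Both integrals are
$O(\|\bar a\|_{C^2}|k\delta|^{-3/2})$.

Insert these expressions in (\ref{mainsum}). By the definition of $\psi_k$, and
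since $\sigma^3=\delta$, the leading terms of a tangent index add up to
$$
-\mu_\alpha a_\alpha(\tau_\alpha)\,\delta^2
\sum_ke^{-w|k|}e^{ik(u_\alpha^*+\omega_\alpha)}
=\mu_\alpha a_\alpha(\tau_\alpha)\,\Psi''(u_\alpha^*+\omega_\alpha).
$$
By (\ref{count}) and (\ref{sums}), the errors add up to at most
$$
C\delta\sum_k|k|^{-1}(1+w|k|)^2e^{-w|k|}\leq C\delta h|\log\delta|\leq\delta^2 .
$$
This proves the lemma. \qed

\subsection{}
\textsc{Proof of Proposition \ref{notube} (b) : }
Suppose that $\Gamma$ is an $(R,\delta)$-tube of $L+V$. By (\ref{twotimes}),
there are $t_0\in\{t_1,t_2\}$, a chart, and a coordinate $l$ such that the
function
$$
e(z)=\big(\gamma_z(t_0)\big)_l
$$
has oscillation at least $\delta/C$ on $\Gamma$. We can choose the chart so
that the points $\gamma_z(t_0)$ lie in $K$, at distance at least $1/C$ from its
boundary.

Fix one orbit of the tube. Choose $x^0$ within $n\sigma$ of its position at
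time $t_0$, and then $p$ such that $J_\alpha\leq1$ for this orbit. This defines
an index $\alpha$. For every orbit of the tube we have
$J_\alpha\leq1+C\delta/\sigma^2\leq2$. By (\ref{convex}), $\alpha$ is tangent
for each of them, with $|\tau_\alpha|\leq1$, and $\rho_\alpha=1$ at the point
of tangency.

The critical value $u_\alpha^*(z)$ is the minimum of
$\phi_\alpha(\gamma_z(t),t)$ for $|t-t_0|\leq4\sigma$, so it is continuous in
$z$. On this interval, for $z,z'\in\Gamma$,
$$
\phi_\alpha(\gamma_{z'}(t),t)-\phi_\alpha(\gamma_z(t),t)
=e(z')-e(z)+O(\sigma\delta).
$$
Hence $u_\alpha^*(\Gamma)$ is an interval of length at least $\delta/C>h$.
Choose $z\in\Gamma$ with $u_\alpha^*(z)+\omega_\alpha\in h\Zm$, and then
$z'\in\Gamma$ with $|e(z')-e(z)|\geq\delta/C$.

We use the notation of \ref{chart}, with $P=V$. Since the equation of $L+V$ is
uniformly Lipschitz, $\|\xi\|_{C^2}\leq C\delta$. The curves
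$\exp_\gamma(s\chi_\lambda\xi)$ are therefore $C\delta$-close to $\gamma$ in
$C^2$, and are almost extremal on each interval $[j,j+1]$. So (\ref{dV})
implies (\ref{first}), and (\ref{lower}) holds.

Let $\zeta=\chi_\delta\xi$. Then
$D^2V(t,0)[Z_\delta,Z_\delta]=\nabla^2V(\zeta,\zeta)$, and
$$
\sum_{j\in\Zm}\|\zeta\|_{C^2[j,j+1]}^2\leq C\delta .
$$
Apply Lemma \ref{secondvar} on each interval $[j,j+1]$. Since
$\Psi''\leq\delta^2$, the errors and the positive terms contribute at most
$C\delta^3$ in total. For the chosen index $\alpha$ and the interval $[0,1]$,
we have $d\phi_\alpha(\zeta)=e(z')-e(z)+O(\sigma\delta)$ at the point of
tangency. Thus $a_\alpha(\tau_\alpha)\geq\delta^2/C$, and by (\ref{ridge}) the
corresponding term is at most $-\delta^{3-\nu}/C$. We obtain
$$
\int_\Rm\nabla^2V(\zeta,\zeta)\,dt\leq C\delta^3-\delta^{3-\nu}/C,
$$
which contradicts (\ref{lower}) for small $\delta$. \qed

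\end{document}
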